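\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\Lie}{\mathcal L}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Rotating black holes in equilibrium]
{Rotating black holes in equilibrium in de Sitter space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a positive cosmological constant can hold any number of rotating black holes in equilibrium. The mass ratios and the subextremal spins are arbitrary, provided the masses are small. The solutions come from an adiabatic family joining the linearized Einstein operator of de Sitter space to those of the Kerr metrics. As a consequence, small Kerr--de Sitter spacetimes share their cosmological horizon area and angular momentum with families of vacuum solutions of arbitrarily large dimension.
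\end{abstract}

\maketitle

\section*{Introduction}

A stationary axisymmetric solution of $\Ric(g)=\Lambda g$ that is invariant under simultaneous reversal of time and angle has the form
\begin{equation}\label{Form}
 g=-\frac{\rho^2}{X}\,dt^2+X(d\varphi-\omega\,dt)^2+q ,
\end{equation}
where $q$ is a metric on a surface and $\rho,X,\omega$ are functions on it. The boundary of the surface consists of horizons and segments of the axis. The balance problem asks whether such a metric can contain several black holes without conical singularities on the axis between them.

For asymptotically flat metrics, with $\Lambda=0$, the answer is negative. See \cite{BM} for the static case, \cite{NH} for two rotating black holes, and \cite{HKWX,HLZ} for the recent general results. For $\Lambda>0$ the expansion of space can oppose the attraction, and static solutions with more than two horizons were contemplated in \cite{BGH}. Dias, Gibbons, Santos and Way \cite{DGSW} found static binaries numerically, near Newtonian central configurations. Static solutions with many black holes have since been constructed rigorously by Ozuch (see the account in \cite{LR2}), by LeFloch and Rozoy \cite{LR1,LR2}, and in \cite{Many}.

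The rotating problem was raised in \cite{DGSW}, together with the possibility that rotation makes uniqueness fail continuously. Spinning binaries were then computed numerically in \cite{DSW}. To our knowledge their existence has not been proved, even for small spins. The gluing constructions of Hintz \cite{Hintz1,Hintz2} do allow several Kerr black holes, but the spacetimes they produce are dynamical. In this paper we solve the rotating problem for any number of small black holes, throughout the subextremal range.

Two features of the static problem are lost with rotation. First, a static metric has a Riemannian counterpart, and its equations are elliptic on a time slice. A rotating black hole has an ergoregion, and each horizon is generated by a different Killing field. Second, the natural inner product on tensors becomes indefinite, so the Bochner arguments that control the gauge and the kernel are unavailable.

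Our scheme resembles that of Albin and Melrose \cite[\S2]{AM}. They compare operators modeled on hyperbolic space with operators modeled on Euclidean space by placing both in one adiabatic family. Invertibility of the normal operators at the Euclidean end persists for small values of the parameter, and carries Fredholm information to the hyperbolic end. The same degeneration occurs here: the static patch of de Sitter space is conformal to $\R\times\mathbb H^3$, and letting $\Lambda\to0$ flattens $\mathbb H^3$ to $\R^3$. We place the linearized Einstein operators for $\Lambda>0$ and $\Lambda=0$ in one family and determine the kernels of its normal operators. This transfers exactly one obstruction from each Kerr metric to the problem with $\Lambda>0$. Only the adiabatic viewpoint is borrowed, and uniform H\"older estimates take the place of the pseudodifferential calculus.

Normalize $\Lambda=3$. Given $m_1,\dots,m_N>0$, the function
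\begin{equation}\label{Potential}
 W(p)=\frac12\sum_i m_ip_i^2+\sum_{i<j}\frac{m_im_j}{p_j-p_i},
 \qquad p_1<\dots<p_N,
\end{equation}
is proper and satisfies $\operatorname{Hess}W\ge\operatorname{diag}(m_i)$. Its unique critical point $p^*$ is Moulton's collinear central configuration \cite{Moulton}.

\begin{theorem}\label{Main}
Let $N\geq1$, let $|a_i|<m_i$ for $1\le i\le N$, and put $\sigma_i=(m_i^2-a_i^2)^{1/2}$. For all sufficiently small $\eps>0$ there is a smooth Lorentzian metric $g$ with $\Ric(g)=3g$ on $\R\times\operatorname{int}\Sigma$, where $\Sigma\subset\R^3$ is a closed ball with $N$ disjoint open balls removed, with the following properties.
\begin{enumerate}
\item The metric has the form \eqref{Form} and is smooth across the axis. The slices $t=\mathrm{const}$ are spacelike.
\item The outer boundary sphere $H_0$ and the inner spheres $H_1,\dots,H_N$ are bifurcation surfaces of Killing horizons, across which $g$ extends as a smooth metric. The generators are $\pa_t+\Omega_i\pa_\varphi$ and the surface gravities are $\kappa_i$, where $\kappa_0=1$, $\Omega_0=0$ and
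\[
 \kappa_i=\frac{\eps^{-3}\sigma_i}{2m_i(m_i+\sigma_i)},\qquad
 \Omega_i=\frac{\eps^{-3}a_i}{2m_i(m_i+\sigma_i)},\qquad i\geq1 .
\]
\item The sphere $H_i$ is centered at $(0,0,\eps p_i)$, with $p=p^*+O(\eps^{2/3})$. As $\eps\to0$, the metric $\eps^{-6}g$ converges near $H_i$ to the Kerr metric with parameters $(m_i,a_i)$. Away from the origin, $g$ converges to the de Sitter metric. Both limits are in $C^2$ on compact sets, horizons included.
\item The Komar angular momentum of $H_i$ is $\eps^6(m_ia_i+O(\eps^2))$.
\end{enumerate}
The smallness condition on $\eps$ is uniform on compact sets of parameters.
\end{theorem}

If $a_i\ne0$, then $\pa_t$ is spacelike on $H_i$ away from the poles, so the $i$th black hole has an ergoregion. The spins may have either sign. When they all vanish the theorem gives configurations of the kind already known. We make no claim about large or extremal black holes, or about stability.

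In the absence of a spatial infinity, the natural global charges are the area and the angular momentum of the cosmological horizon $H_0$. These do not determine the solution. Call two solutions equivalent if they are related by an isometry preserving $\pa_t$, $\pa_\varphi$ and the numbering of the horizons.

\begin{corollary}\label{Hair}
Let $N\geq2$ and $0<j_0<1$. For all sufficiently small $\mu>0$ and all $|j|\le j_0$, there are pairwise inequivalent solutions with $N$ black holes as above, indexed by an open subset of $\R^{2N-2}$, for all of which
\[
 \operatorname{Area}(H_0)=4\pi-8\pi\mu,\qquad J(H_0)=j\mu^2 .
\]
\end{corollary}

For the Kerr--de Sitter metric with small mass $M$ and $|a|<M$, these charges are $4\pi-8\pi M+O(M^2)$ and $Ma(1+O(M^2))$. The corollary therefore applies to the charges of every sufficiently small Kerr--de Sitter black hole with $|a|/M$ bounded away from $1$.

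Section \ref{Circular} introduces the class of tensors on which the equations are elliptic, and describes the model operators. Section \ref{Adiabatic} constructs the adiabatic family and inverts it uniformly, up to $N$ obstructions. Section \ref{Perturb} solves the nonlinear equation modulo these obstructions. In Section \ref{Balance} they are identified with Newtonian forces, and the two results are proved. The kernel of the Kerr model is computed in an appendix.

\section{Circular tensors and model operators}\label{Circular}

Let $\Sigma\subset\R^3$ be a closed region bounded by round spheres centered on the $x_3$-axis, and let $K=\pa_\varphi$ generate the rotations about this axis. A real tensor on $\R_t\times\operatorname{int}\Sigma$ is \emph{circular} if it is invariant under translations in $t$, under rotations, and under $(t,\varphi)\mapsto(-t,-\varphi)$. A circular one-form has no $dt$ or $d\varphi$ component. A circular metric has no terms mixing $dt,d\varphi$ with the other two coordinates.

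To each boundary sphere $H$ we attach constants $\kappa>0$ and $\Omega$. Let $(R,\theta,\varphi)$ be polar coordinates about its center, let $R_H$ be its radius, and set
\[
 s=|\log(R/R_H)|,\qquad \psi=\varphi-\Omega t .
\]
In the corotating coordinates the components of a circular tensor are still independent of $t$. Substitute $dt=-i\,d\tau$, and regard $(s,\kappa\tau)$ as polar coordinates on a small disc $D$ and $(\theta,\psi)$ as coordinates on $S^2$. The result is a complex tensor on $(D\setminus0)\times S^2$, invariant under the two-torus. We call $D\times S^2$ the \emph{horizon chart}. From now on, saying that a circular tensor is smooth or $C^{k,\alpha}$ includes the requirement that it extend with that regularity to each horizon chart.

The substitution is a constant linear change of variables on which the components do not depend, so it commutes with curvature and covariant differentiation. Integrals over $\Sigma$ are taken with the spacetime volume per unit $t$. Near $H$ they are constant multiples of integrals over $D\times S^2$, so integration by parts produces no terms at $H$. The complex metrics, which go back to \cite{BMY}, serve only to encode boundary conditions. Each horizon has its own chart, and no matching of temperatures is required.

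A smooth circular Lorentzian metric is \emph{admissible} if the slices $t=\mathrm{const}$ are spacelike and its complex form is positive definite along each $\{0\}\times S^2$. Smooth invariant symmetric tensors on $D\times S^2$ are built from
\[
 ds^2+\kappa^2s^2d\tau^2,\qquad s\,ds,\qquad s^2d\tau
\]
and tensors on $S^2$, with coefficients smooth in $s^2$. On returning to $t$, these expressions are smooth in the Kruskal coordinates $s\cosh\kappa t$ and $s\sinh\kappa t$. An admissible metric therefore extends smoothly across a Killing horizon with bifurcation surface $H$, generator $\pa_t+\Omega\pa_\varphi$ and surface gravity $\kappa$.

Write $E(g)=\Ric(g)-3g$. Let $\delta^*\xi$ be the symmetrized covariant derivative of a one-form, and let
\[
 B_gh=-\operatorname{div}h+\tfrac12d\tr h
\]
be the Bianchi operator. With $\Delta_L$ the Lichnerowicz operator, we have \cite[Chapter 1]{Besse}
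\begin{equation}\label{Identities}
\begin{gathered}
 B_gE(g)=0,\qquad \Ric'_g(h)=\tfrac12\Delta_Lh-\delta^*B_gh,\\
 P_g:=2B_g\delta^*=-\Box_g-\Ric(g).
\end{gathered}
\end{equation}
Set $L_g=\Delta_L-6$. The next lemma is a version of the observation in \cite{AKW} that ergoregions need not destroy ellipticity in harmonic gauge.

\begin{lemma}\label{Elliptic}
Let $g$ be admissible. Locally, each of $L_g$ and $P_g$ agrees on circular tensors with a strongly elliptic operator with scalar principal symbol. In particular, Schauder estimates and elliptic regularity hold. If $\Sigma$ is compact, both operators are Fredholm of index zero from circular $C^{2,\alpha}$ tensors to circular $C^{0,\alpha}$ tensors.
\end{lemma}

\begin{proof}
Let $A$ be either operator. In a horizon chart its symbol is $g^{-1}$, whose real part is positive definite if $D$ is small. Elsewhere $A$ acts on Cartesian components that are independent of $t$. Its symbol is then the spatial block of $g^{-1}$, namely the inverse of the slice metric minus $(X\omega^2/\rho^2)K\otimes K$. Since $\Lie_K$ annihilates circular tensors, we may replace $A$ by $A-C\Lie_K^2$. For large $C$ this has positive definite symbol.

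These local operators commute with the symmetries. Hence, by averaging, a circular weak solution tested against circular tensors is a weak solution in each chart. Patch invariant Hermitian metrics and the local G\aa rding inequalities with an invariant partition of unity. The Lax--Milgram lemma and elliptic regularity show that $A+C'$ is invertible for large $C'$. It differs from $A$ by a compact operator.
\end{proof}

We need two explicit admissible metrics. Let $\eta=-dt^2+dx^2$. The de Sitter metric on $|x|\le2$ is
\begin{equation}\label{dS}
\begin{aligned}
 g_0&=-\Big(\frac{4-|x|^2}{4+|x|^2}\Big)^2dt^2+\frac{16\,dx^2}{(4+|x|^2)^2}\\
 &=\eta+|x|^2\big(dt^2-\tfrac12dx^2\big)+O(|x|^4).
\end{aligned}
\end{equation}
It has $\kappa=1$ and $\Omega=0$, and the substitution $dt=-i\,d\tau$ turns it into the round metric on $S^4$.

For the Kerr metric with $|a|<m$, put
\begin{gather*}
 \sigma=(m^2-a^2)^{1/2},\qquad r=m+\sigma\cosh s,\qquad \varrho^2=r^2+a^2\cos^2\theta,\\
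 \Pi=(r^2+a^2)^2-a^2\sigma^2\sinh^2s\,\sin^2\theta .
\end{gather*}
The metric is \eqref{Form} with
\begin{equation}\label{Kerr}
 \rho=\sigma\sinh s\sin\theta,\quad X=\frac{\Pi\sin^2\theta}{\varrho^2},\quad
 \omega=\frac{2mar}{\Pi},\quad q=\varrho^2(ds^2+d\theta^2).
\end{equation}
Taking $R=\frac\sigma2e^s$ as Euclidean radius, it is admissible on $R\ge\sigma/2$, with
\[
 \kappa=\frac{\sigma}{2m(m+\sigma)},\qquad \Omega=\frac{a}{2m(m+\sigma)} .
\]
At infinity it equals
\begin{equation}\label{KerrFar}
 \eta+\frac{2m}{R}(dt^2+dx^2)+O(R^{-2}).
\end{equation}
Here and below, such estimates apply also to derivatives, with the gain of one power of $R$ for each derivative.

The function $z=\sigma\cosh s\cos\theta=x_3+O(R^{-1})$ is smooth and satisfies $\Box z=0$. Hence
\[
 o=\nabla^2z=O(R^{-2})
\]
is trace-free and satisfies $\Delta_Lo=0$. It is not identically zero, because $|dz|$ tends to $1$ at infinity and vanishes at the poles of the horizon. It represents a translation of the black hole along the axis.

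\begin{proposition}\label{Models}
Let $0<\delta<1$. All tensors below are circular.
\begin{enumerate}
\item On a subextremal Kerr metric, a solution of $P\xi=0$ that is $O(R^{-\delta})$ vanishes. A solution of $\Delta_Lh=0$ that is $O(R^{-\delta})$ is a multiple of $o$.
\item If $Q\subset\R^3$ is finite and nonempty, a harmonic function on $\R^3\setminus Q$ bounded by $C\dist(\cdot,Q)^{-\delta}$ vanishes.
\item On $0<|x|\le2$, a solution of $L_{g_0}h=0$ or $P_{g_0}\xi=0$ bounded by $C|x|^{-\delta}$ vanishes.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is proved in the appendix. In (2) the singularities are removable because $\delta<1$, and Liouville's theorem applies.

In (3) we obtain a complex solution on $S^4$ minus a circle. The singularity has codimension three and is again removable. On $S^4$, the operator $L$ is $\nabla^*\nabla+2$ on trace-free tensors and $\nabla^*\nabla-6$ on the trace. The scalar eigenvalues are $0,4,10,\dots$, so $L$ is injective.

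The operator $P$ is the Hodge Laplacian minus $6$. The Hodge eigenvalues on one-forms are $4,10,\dots$ on exact forms and $6,12,\dots$ on coexact forms, and the eigenvalue $6$ belongs to the Killing forms. The Killing fields that commute with the maximal torus of $SO(5)$ are spanned by $\pa_\tau$ and $\pa_\varphi$. No nonzero combination of these is dual to a circular one-form.
\end{proof}

\section{Adiabatic limit of de Sitter to Kerr}\label{Adiabatic}

Let $(m,a,p)$ range over a compact set of parameters with $|a_i|<m_i$ and $p_1<\dots<p_N$. Constants are uniform on this set. We identify $p_i$ with $(0,0,p_i)$ and put
\[
 \mu=\eps^3,\qquad r_i=|x-\eps p_i|,\qquad w=\min_i r_i .
\]
Let $\Sigma$ be the region where $|x|\le2$ and $r_i\ge\mu\sigma_i/2$ for all $i$. Let $g_i$ be the Kerr metric with parameters $(\mu m_i,\mu a_i)$ centered at $\eps p_i$. Attach to the boundary spheres the constants $\kappa_i,\Omega_i$ of Theorem \ref{Main}.

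As $\eps\to0$ these regions resolve into faces of three kinds. There is a de Sitter face with coordinate $x$, a Euclidean face with coordinate $x/\eps$, and $N$ Kerr faces with coordinates $(x-\eps p_i)/\mu$. The operators of Proposition \ref{Models} are the normal operators at these faces.

Choose a smooth cutoff $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Fix $b>\max\sigma_i$ so large that $g_i-\eta$ is small for $r_i\geq b\mu$. With $\chi_0=\chi(2|x|)$ and $\chi_i=\chi(r_i/b\mu)$, define
\begin{equation}\label{Approx}
 \bar g=\sum_{i=1}^N\chi_ig_i+\Big(1-\sum_{i=1}^N\chi_i\Big)
 \Big(g_0+\chi_0\sum_{j=1}^N(g_j-\eta)\Big).
\end{equation}
This equals $g_i$ near $H_i$ for $0\le i\le N$, and it is admissible for small $\eps$.

Cover $\Sigma$ by the horizon charts, with discs of small fixed radius, and by Euclidean balls whose radii are a small fixed multiple of $w$. On the balls, measure tensors with $dt^2+dx^2$. In the horizon charts use the product metric of $D\times S^2$, multiplied by $\mu^2$ when $i\ge1$. Let $|T|_{k,\alpha}(x)$ be the $C^{k,\alpha}$ norm in a chart containing $x$, with all derivatives and H\"older quotients scaled by $w$. The notation $T=O(F)$ includes scaled derivatives. Fix $0<\alpha<1$ and set
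\[
 \|T\|_{k,\delta}=\sup_{x\in\Sigma}\,(w/\mu)^\delta\,|T|_{k,\alpha}(x).
\]
In these charts $\bar g$ and its inverse are $O(1)$, and Lemma \ref{Elliptic} holds uniformly after scaling. Thus, for $A=L_{\bar g}$ or $P_{\bar g}$,
\begin{equation}\label{Schauder}
 \|T\|_{2,\delta}\le C\big(\|w^2AT\|_{0,\delta}+\sup\,(w/\mu)^\delta|T|\big).
\end{equation}

\begin{lemma}\label{Error}
Where $w=r_i$ and $|x|\le1$, we have $\bar g-g_i=O(\eps^2+w^2)$. Moreover,
\[
 \|w^2E(\bar g)\|_{0,1/3}\le C\eps^2 .
\]
\end{lemma}

\begin{proof}
Put $e_0=g_0-\eta$ and $e_j=\chi_0(g_j-\eta)$. Where $w=r_i$ we have $r_j\ge c\eps$ for $j\neq i$. Hence, for $|x|\le 1$,
\[
 e_0=O(\eps^2+w^2),\qquad e_i=O(\mu/w),\qquad e_j=O(\eps^2)\quad(j\ne 0,i).
\]
This gives the first assertion.

For the second, we claim that
\begin{equation}\label{Pointwise}
 w^2E(\bar g)=O\big((\mu/w)(\eps^2+w^2)\big).
\end{equation}
For $r_i\le2b\mu$ this follows from the first assertion and $\Ric(g_i)=0$. For $|x|\ge1$ the left side vanishes. In the remaining region $\bar g=\eta+\sum_{j\geq0}e_j$, and Taylor's formula gives
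\[
 E(\bar g)=E(\eta+e_0)+\sum_{j\ge1}\big(E(\eta+e_j)-E(\eta)\big)+w^{-2}\mathcal R .
\]
Here $\mathcal R$ is bounded by products of the scaled norms of two distinct $e_j$, and so by the right side of \eqref{Pointwise}. The first term is zero. The $j$th summand is $-3e_j$ where $\chi_0=1$, and is $O(\mu)$ elsewhere. This proves \eqref{Pointwise}.

Multiplying by $(w/\mu)^{1/3}$ gives the bound $\eps^2(\mu/w)^{2/3}+\mu^{2/3}w^{4/3}\le C\eps^2$.
\end{proof}

On the Kerr metric with parameters $(m_i,a_i)$, choose a smooth circular symmetric tensor $f^i$, supported in $b\le R\le2b$, with
\[
 \int\langle f^i,o\rangle=1 .
\]
This is possible because $o$ is real analytic and nonzero. The choice can be made smoothly in the parameters. Let $f_i$ be the tensor on $\Sigma$ whose Cartesian components are $\mu^{-2}f^i_{ab}((x-\eps p_i)/\mu)$. For a tensor $h$ on $\Sigma$, let $\ell_i(h)=\int\langle f^i,h\rangle$, where the components of $h$ are regarded as functions of $(x-\eps p_i)/\mu$.

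\begin{proposition}\label{Inverse}
Let $0<\delta<1$. For small $\eps$, the map
\[
 (h,\lambda)\longmapsto
 \Big(w^2\big(\tfrac12L_{\bar g}h-\textstyle\sum_i\lambda_if_i\big),\ \ell_1(h),\dots,\ell_N(h)\Big),
 \qquad\lambda\in\R^N,
\]
is an isomorphism. Its inverse is bounded uniformly in $\eps$, for the norms $\|\cdot\|_{2,\delta}$ and $\|\cdot\|_{0,\delta}$ on the tensor components. Also,
\[
 \|\xi\|_{2,\delta}\le C\|w^2P_{\bar g}\xi\|_{0,\delta}
\]
for circular one-forms $\xi$.
\end{proposition}

\begin{proof}
The map has index zero by Lemma \ref{Elliptic}, so it suffices to prove a uniform lower bound. If this fails, there are $\eps_n\to0$, convergent parameters, and pairs with $\|h_n\|_{2,\delta}+|\lambda_n|=1$ whose images tend to zero. We pass to subsequences freely.

At the $i$th Kerr face, $h_n$ converges in $C^2_{\rm loc}$ to a tensor $h=O(R^{-\delta})$ satisfying
\[
 \tfrac12\Delta_Lh=\lambda_if^i,\qquad \ell_i(h)=0 .
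\]
Pair the equation with $o$ and apply Green's formula. The boundary term at radius $R$ is $O(R^{-1-\delta})$, so $\lambda_i=0$. By Proposition \ref{Models}(1), $h$ is a multiple of $o$, and $\ell_i(h)=0$ gives $h=0$.

Thus $\lambda_n\to0$. By \eqref{Schauder} there are points $x_n$ with
\[
 (w_n/\mu_n)^\delta|h_n(x_n)|\ge c>0,\qquad w_n=w(x_n).
\]
The preceding paragraph shows that $w_n/\mu_n\to\infty$. Two cases remain.

If $w_n\to0$, translate $x_n$ to the origin and dilate by $1/w_n$. The centers that stay bounded converge to a finite set $Q$ at distance $1$ from the origin. By \eqref{Approx}, the metrics converge to $\eta$ away from $Q$. The components of $(w_n/\mu_n)^\delta h_n$ converge to harmonic functions bounded by $C\dist(\cdot,Q)^{-\delta}$, not all of which vanish at the origin. This contradicts Proposition \ref{Models}(2).

If $w_n$ is bounded below, then $\mu_n^{-\delta}h_n$ converges on $0<|x|\le2$ to a nonzero solution of $L_{g_0}h=0$ bounded by $C|x|^{-\delta}$. This contradicts Proposition \ref{Models}(3).

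The estimate for $P_{\bar g}$ follows from the same argument without $\lambda$ and $\ell_i$, since all three of its models are injective.
\end{proof}

\section{Perturbations of the approximate metric}\label{Perturb}

We now look for $g=\bar g+h$ satisfying the Einstein equation in Bianchi gauge, up to the $N$ obstructions:
\begin{equation}\label{Modified}
 E(g)+\delta_g^*\xi=\sum_i\lambda_if_i,\qquad \xi=B_{\bar g}h,\qquad \ell_i(h)=0 .
\end{equation}

\begin{proposition}\label{Solve}
For small $\eps$, equation \eqref{Modified} has a solution with $g$ admissible and
\begin{equation}\label{Bounds}
 \|h\|_{2,1/3}+|\lambda|\le C\eps^2,\qquad \|\xi\|_{2,3/4}\le C|\lambda|/\mu .
\end{equation}
It depends continuously on $(m,a,p)$. If $\lambda=0$, then $\Ric(g)=3g$.
\end{proposition}

\begin{proof}
By \eqref{Identities}, the left side of the first equation in \eqref{Modified} is
\[
 E(\bar g)+\tfrac12L_{\bar g}h+\mathcal Q(h),
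\]
where $\mathcal Q$ is a second order operator vanishing quadratically at $h=0$. The weight $(w/\mu)^{1/3}$ is bounded below. Therefore, for small $h$ and $h'$,
\[
 \|w^2(\mathcal Q(h)-\mathcal Q(h'))\|_{0,1/3}
 \le C\big(\|h\|_{2,1/3}+\|h'\|_{2,1/3}\big)\|h-h'\|_{2,1/3}.
\]
Lemma \ref{Error}, Proposition \ref{Inverse} and the contraction principle give a unique solution in a ball of radius $C\eps^2$. The equation is quasilinear, and its principal part is a small perturbation of that of $\frac12L_{\bar g}$. With the modification in Lemma \ref{Elliptic} it is therefore an elliptic system, and $h$ is smooth. Since $h$ is small in every chart, $g$ is admissible.

For continuity, fix $\eps$ and identify the regions $\Sigma$ for nearby parameters by equivariant diffeomorphisms that are similarities near the horizons. Identify tensors near $H_i$ through the horizon charts, and elsewhere through these diffeomorphisms. On the overlaps the two identifications are close, so an invariant partition of unity combines them into an isomorphism of the H\"older spaces. The contractions then act on a fixed space and depend continuously on the parameters. So do their fixed points.

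Finally, apply $B_g$ to \eqref{Modified}. By \eqref{Identities},
\[
 P_g\xi=2\sum_i\lambda_iB_gf_i .
\]
The right side is supported where $w$ is comparable to $\mu$, and $w^2$ times it has norm at most $C|\lambda|/\mu$. The operator $w^2(P_g-P_{\bar g})$ has norm $O(\eps^2)$ for any weight. Proposition \ref{Inverse} with $\delta=3/4$ gives the second bound in \eqref{Bounds}. If $\lambda=0$, then $\xi=0$, and hence $E(g)=0$.
\end{proof}

\section{Balance equations}\label{Balance}

It remains to choose the positions so that $\lambda=0$. As in the method of Einstein, Infeld and Hoffmann \cite{EIH}, we read off the force on each black hole from a surface integral taken far outside it. In particular, no expansion of $h$ in the ergoregion is needed.

\begin{proposition}\label{Force}
The solution of Proposition \ref{Solve} satisfies
\[
 \lambda_i=8\pi\eps^4\,\frac{\pa W}{\pa p_i}+O(\eps^{14/3}).
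\]
\end{proposition}

\begin{proof}
Write $\widehat T=T-\frac12(\tr_gT)g$. The tensor $G=\widehat{E(g)}$ is the Einstein tensor plus $3g$, and is divergence-free. Fix $c>0$ with $3c<\min_{j\neq k}|p_j-p_k|$, and set
\[
 I_i=\int_{r_i=c\eps}G_{3j}\,n_j\,dA ,
\]
using Cartesian components, the Euclidean outward normal and Euclidean area. This number is unchanged when coordinates and metric are rescaled together. We compute it at two faces.

\emph{At the Kerr face.} Rescale by $\mu$, so that the sphere is $R=R_*=c\eps^{-2}$. Inside it, Lemma \ref{Error} and \eqref{Bounds} show that $g$ differs from the Kerr metric by $O(\eps^2)$, and that $\xi=O(|\lambda|R^{-3/4})$. Both estimates hold with two scaled derivatives. Let $\zeta=dz$. For the Kerr metric $\delta^*\zeta=o$ and $P\zeta=0$, so
\[
 \delta_g^*\zeta=o+O(\eps^2R^{-1}),\qquad P_g\zeta=O(\eps^2R^{-2}).
\]
Let $\nu$ be the $g$-unit normal, and let $\oint$ denote integration over $R=R_*$ with the measure induced by $g$. The divergence theorem and \eqref{Modified} give
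\begin{align*}
 \oint G(\zeta^\sharp,\nu)
 &=\int\big\langle E(g),\widehat{\delta_g^*\zeta}\big\rangle\\
 &=\lambda_i\int\big\langle f^i,\widehat{\delta_g^*\zeta}\big\rangle
 -\frac12\int\langle\xi,P_g\zeta\rangle
 -\oint\widehat{\delta_g^*\zeta}(\xi^\sharp,\nu).
\end{align*}
The first term on the last line is $\lambda_i(1+O(\eps^2))$. The second is $O(|\lambda|\eps^2R_*^{1/4})$ and the third is $O(|\lambda|R_*^{-3/4})$. Both of these are $O(\eps^{3/2}|\lambda|)$.

On the sphere we have $G=-\widehat{\delta_g^*\xi}=O(|\lambda|R_*^{-7/4})$. There $\zeta^\sharp$, $\nu$ and the measure differ from their Euclidean counterparts by relative errors $O(\eps^2)$. Replacing them costs another $O(\eps^{3/2}|\lambda|)$, so
\begin{equation}\label{Inner}
 I_i=\lambda_i+O(\eps^{3/2}|\lambda|).
\end{equation}

\emph{At the Euclidean face.} Rescale by $\eps$, with $y=x/\eps$, so that the cosmological constant becomes $3\eps^2$. Define
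\[
 U=-\frac{|y|^2}2-\sum_j\frac{m_j}{|y-p_j|},\qquad
 \gamma=\big(1+\tfrac34\eps^2|y|^2\big)^{-2}dy^2 ,
\]
and, with $u=\eps^2U$, the comparison metric
\[
 g'=-e^{2u}dt^2+e^{-2u}\gamma .
\]
Near the sphere $|y-p_i|=c$, equations \eqref{dS}, \eqref{KerrFar} and \eqref{Bounds} give
\[
 g-\eta=O(\eps^2),\qquad g-g'=O(\eps^{8/3})\qquad\text{in }C^2 .
\]
Consequently $G(g)-G(g')$ is the flat linearized Einstein tensor of $g-g'$, up to $O(\eps^{14/3})$. This linear term has zero flux. Indeed, we can cut $g-g'$ off inside the sphere to obtain a $t$-independent tensor on the whole ball, and use the linearized Bianchi identity. So we may compute $I_i$ from $g'$, with error $O(\eps^{14/3})$.

For any metric $-e^{2u}dt^2+e^{-2u}\gamma$, the spatial part of the Einstein tensor is
\[
 \operatorname{Ein}(\gamma)-2\,du\otimes du+|du|_\gamma^2\,\gamma .
\]
Our $\gamma$ has constant curvature $3\eps^2$, so $\operatorname{Ein}(\gamma)=-3\eps^2\gamma$. The spatial part of $G(g')$ is therefore $-\eps^4T+O(\eps^6)$, where
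\[
 T=2\,dU\otimes dU+\big(6U-|dU|^2\big)dy^2 .
\]
Away from the points $p_j$, the Euclidean Laplacian of $U$ is $-3$, so $T$ is divergence-free. We may thus shrink the sphere to $p_i$.

Write $U=-m_i/|y-p_i|+U_i$. The term of $T$ quadratic in the singular part has zero flux by parity. The terms that are bounded or $O(|y-p_i|^{-1})$ contribute nothing in the limit. The remaining cross term in $T_{3j}n_j$ is $2m_i|y-p_i|^{-2}\pa_3U_i$. Hence the flux of $T$ is
\[
 8\pi m_i\,\pa_3U_i(p_i)=-8\pi\,\pa W/\pa p_i ,
\]
and
\begin{equation}\label{Outer}
 I_i=8\pi\eps^4\,\pa W/\pa p_i+O(\eps^{14/3}).
\end{equation}

Taken for all $i$, equations \eqref{Inner} and \eqref{Outer} first give $|\lambda|=O(\eps^4)$, and then the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $p$ vary in a fixed compact neighborhood of $p^*$. By convexity,
\[
 \nabla W(p)\cdot(p-p^*)\ge(\min_i m_i)\,|p-p^*|^2 .
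\]
Proposition \ref{Force} then gives $\lambda(p)\cdot(p-p^*)>0$ on the sphere $|p-p^*|=C\eps^{2/3}$, if $C$ is large and $\eps$ is small. By Brouwer's theorem, $\lambda$ vanishes somewhere inside. For this $p$, the metric of Proposition \ref{Solve} satisfies $\Ric(g)=3g$. Admissibility gives (1) and (2), while \eqref{Approx} and \eqref{Bounds} give (3).

The Komar form is a multiple of $*dK^\flat$. For an Einstein metric its differential is a multiple of $*K^\flat$, which restricts to zero on a slice. So the angular momentum of $H_i$ can be computed on the sphere $r_i=b\mu$. There the rescaled metric is within $O(\eps^2)$ of Kerr, which proves (4). The same argument shows that $J(H_0)=\sum_{i\geq1}J(H_i)$, when all normals point away from the black holes.
\end{proof}

For the corollary we also need the area of the cosmological horizon.

\begin{lemma}\label{Area}
Uniformly in the parameters, the metric of Proposition \ref{Solve} satisfies
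\[
 \operatorname{Area}(H_0)=4\pi-8\pi\mu\sum_im_i+o(\mu).
\]
\end{lemma}

\begin{proof}
Take any sequence $\eps\to0$ with convergent parameters, and let $M=\lim\sum_i m_i$. By \eqref{Bounds}, $h=O(\mu w^{-1/3})$ in scaled $C^{2,\alpha}$ norms. Along a subsequence, $\mu^{-1}(g-g_0)$ therefore converges in $C^2_{\rm loc}$ on $0<|x|\le2$ to a tensor
\[
 e=\frac{2M}{|x|}(dt^2+dx^2)+O(|x|^{-1/3}),
\]
where the expansion holds near the origin with two derivatives. Since $|\lambda|=O(\eps^4)$, the second bound in \eqref{Bounds} gives $\xi=O(\eps^{13/4})=o(\mu)$ in $C^2$ on compact sets. Hence $E'_{g_0}(e)=0$.

Average $e$ over $SO(3)$ and over $t\mapsto-t$. This preserves the equation, the expansion and the first variation of the area of $H_0$.

For a spherically symmetric metric with area radius $\hat r$, the Misner--Sharp mass is
\[
 \mathfrak m=\tfrac12\hat r\,(1-|d\hat r|^2-\hat r^2).
\]
Its differential is linear in $E$, so its variation $\dot{\mathfrak m}$ along $e$ is constant. The expansion at the origin gives $\dot{\mathfrak m}=M+O(|x|^{2/3})$. On $H_0$ the background has $\hat r=1$ and $d\hat r=0$, so $\dot{\mathfrak m}$ is minus the variation of $\hat r$. The variation of the area is therefore $-8\pi M$.
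\end{proof}

\begin{proof}[Proof of Corollary \ref{Hair}]
Put $\eps=\mu^{1/3}$. Let $(m_i,a_i)_{i<N}$ range over a relatively compact open set of subextremal parameters, with the masses so small that
\[
 m_N^*=1-\sum_{i<N}m_i,\qquad a_N^*=\frac1{m_N^*}\Big(j-\sum_{i<N}m_ia_i\Big)
\]
are uniformly subextremal for $|j|\le j_0$. For the metric of Proposition \ref{Solve}, let $J$ be the sum of the Komar integrals over the spheres $r_i=b\mu$. Consider the continuous map
\[
 (p,m_N,a_N)\longmapsto
 \Big(\frac{\lambda}{8\pi\eps^4},\ \frac{4\pi-\operatorname{Area}(H_0)}{8\pi\mu}-1,\ \frac J{\mu^2}-j\Big).
\]
By Proposition \ref{Force}, Lemma \ref{Area} and the computation of $J$ above, it converges uniformly as $\eps\to0$ to
\[
 \Big(\nabla W,\ \sum_i m_i-1,\ \sum_i m_ia_i-j\Big).
\]
The limit vanishes at $(p^*,m_N^*,a_N^*)$. Its Jacobian there is block triangular with invertible diagonal blocks. By degree theory the original map also has a zero, for all $\eps$ below a uniform threshold. This zero is a solution with the required charges.

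Finally, $(m_i,a_i)$ is determined by $(\kappa_i,\Omega_i)$. Indeed, $\Omega/\kappa=a/\sigma$ fixes the ratio $a/m$, and $\kappa$ then fixes the scale. Different choices of $(m_i,a_i)_{i<N}$ therefore give inequivalent solutions.
\end{proof}

\appendix
\section{Zero modes of the Kerr metric}

We prove Proposition \ref{Models}(1). The central step is Carter's linearized uniqueness argument \cite{Carter}, in harmonic map form \cite{Weinstein}. Zero modes without symmetry are treated in \cite{AHW}, but we give a direct proof with the boundary conditions needed here. Throughout, $g$ is the metric \eqref{Kerr}. By Lemma \ref{Elliptic} and rescaling, the solutions considered are smooth and their decay extends to all derivatives.

Double the half-strip $s\ge0$, $0\le\theta\le\pi$ across its sides to obtain the cylinder
\[
 \mathcal C=\R_s\times(\R/2\pi\mathbb Z)_\theta .
\]
Call a tensor on $\mathcal C$ \emph{even} if it is invariant under $s\mapsto-s$ and under $\theta\mapsto-\theta$. Smooth circular functions, one-forms and vector fields correspond exactly to smooth even ones on $\mathcal C$. This follows from Whitney's theorem on even functions.

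\begin{lemma}\label{OneForms}
If $\xi=O(R^{1-\delta})$ is circular and $P\xi=0$, then $\xi$ is a multiple of $dz$. In particular, a decaying solution vanishes.
\end{lemma}

\begin{proof}
For a circular function, $\Box u=0$ reads
\[
 \pa_s(\rho\,\pa_su)+\pa_\theta(\rho\,\pa_\theta u)=0 .
\]
Expand $u$ in Legendre polynomials of $\cos\theta$. The $l$th coefficient is smooth at $s=0$, so it is a multiple of the $l$th Legendre polynomial of $\cosh s$, which grows like $R^l$. Hence a solution that is $o(R^2)$ is a combination of $1$ and $z$.

Since $g$ is Ricci-flat, $P$ is the Hodge operator. Thus $\operatorname{div}\xi$ is a decaying solution of $\Box u=0$, and so vanishes. It follows that $d{*}d\xi=0$. Writing $d\xi=F\operatorname{vol}_q$, this says $d(\rho F)=0$. As $F$ is bounded near the axis, $F=0$. So $\xi=du$ with $u$ circular, $\Box u=0$ and $u=O(R^{2-\delta})$.
\end{proof}

Now let $h=O(R^{-\delta})$ be circular with $\Delta_Lh=0$. Linearizing the Bianchi identity and using \eqref{Identities} gives $PB_gh=0$. Lemma \ref{OneForms} implies $B_gh=0$, and hence $\Ric'_g(h)=0$.

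We use the standard reduction of $\Ric(g)=0$ for metrics of the form \eqref{Form}; see \cite{Weinstein}. It has three consequences.
\begin{enumerate}
\item[(R1)] The function $\rho$ is harmonic for $q$.
\item[(R2)] The form $(X^2/\rho)*_qd\omega$ is closed. If $Y$ is a primitive, then $(X,Y)$ solves the Euler--Lagrange equations of
\[
 \int\rho\,X^{-2}\big(|dX|^2+|dY|^2\big)\operatorname{vol}_q .
\]
\item[(R3)] The trace-free part of $\nabla_q^2\rho$ is determined by the conformal class of $q$, by $\rho,X,\omega$, and by their first derivatives.
\end{enumerate}
These come from identities for the components of $\Ric$, so their linearizations hold for any circular solution of the linearized equation.

\subsection*{Boundary conditions}
Let $\dot q,\dot X,\dot\rho,\dot\omega$ be the variations determined by $h$. The vector field $V=\pa_t+\omega K$ is smooth and vanishes at $s=0$ in the horizon chart. We have
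\[
 h(K,K)=\dot X,\qquad h(V,K)=-X\dot\omega,\qquad
 h(V,V)=-\frac{\rho^2}X\Big(\frac{2\dot\rho}\rho-\frac{\dot X}X\Big).
\]
The left sides are smooth even functions. The first two vanish on the axis and the last two vanish at $s=0$. It follows that $\dot X/X$, $\dot\rho/\rho$ and $\dot\omega$ are smooth and even on $\mathcal C$, as is $\dot q$. With all derivatives in $(s,\theta)$,
\[
 \varrho^{-2}\dot q,\ \ \dot X/X,\ \ \dot\rho/\rho=O(e^{-\delta|s|}),\qquad
 \dot\omega=O(e^{-(1+\delta)|s|}).
\]
At a fixed point of a rotation, an invariant symmetric form on the normal plane is a multiple of the Euclidean one. Therefore
\begin{align}
 \dot X/X&=\dot q_{\theta\theta}/q_{\theta\theta}&&\text{on the axis},\label{AxisBC}\\
 \dot\omega=0,\qquad 2\dot\rho/\rho-\dot X/X&=\dot q_{ss}/q_{ss}&&\text{at }s=0.\label{HorizonBC}
\end{align}
The same two conditions hold for $\Lie_Zg$, whenever $Z$ is a smooth circular vector field.

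\subsection*{Conformal gauge}
We seek $Z=Z^s\pa_s+Z^\theta\pa_\theta$ such that $\dot q-\Lie_Zq$ is a multiple of $q$. This is the equation
\[
 (\pa_s+i\pa_\theta)(Z^s+iZ^\theta)
 =\varrho^{-2}\big(\tfrac12(\dot q_{ss}-\dot q_{\theta\theta})+i\dot q_{s\theta}\big).
\]
Expand in Fourier series in $\theta$. Since $\delta<1$, each nonzero mode has a unique solution that is $O(e^{-\delta|s|})$, and these sum to a smooth solution with the same decay. For the zero mode, integrate from $s=0$. By uniqueness, $Z$ is even. For some real constant $c$,
\[
 Z=-c\,\pa_s+O(e^{-\delta s})\qquad\text{as }s\to+\infty .
\]

For $h_1=h-\Lie_Zg$ we then have
\[
 \dot\rho/\rho=c+O(e^{-\delta s}),\qquad \dot X/X=2c+O(e^{-\delta s}),\qquad
 \dot\omega=O(e^{-(1+\delta)s}).
\]
The variation of $q$ is now conformal, so (R1) shows that $\dot\rho$ is harmonic on the flat cylinder. The harmonic function $\dot\rho-c\rho$ is odd in $\theta$ and is $O(e^{(1-\delta)|s|})$. All its Fourier coefficients therefore vanish, and $\dot\rho=c\rho$.

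\subsection*{Removing the Kerr parameters}
Choose the orientation so that
\[
 \pa_\theta Y=-\frac{X^2}\rho\,\pa_s\omega,\qquad \pa_sY=\frac{X^2}\rho\,\pa_\theta\omega .
\]
The variation $\dot Y$ determined by $h_1$ is found by linearizing these formulas. Both $\omega$ and $\dot\omega$ are even, and both are constant on $s=0$. Hence $d\dot Y$ is smooth on the closed half-strip, and $\pa_s\dot Y=0$ on the axis. Thus $\dot Y$ is constant on each of $\theta=0$ and $\theta=\pi$.

For the Kerr metric itself, $\omega\sim2J/r^3$ with $J=ma$, and integration at large $s$ gives
\[
 Y|_{\theta=\pi}-Y|_{\theta=0}=8J .
\]
The pair $(\sigma,J)$ is a system of coordinates on the subextremal Kerr family. Let $k$ be the variation of \eqref{Kerr}, at fixed $(t,\varphi,s,\theta)$, with $\dot\sigma=c\sigma$ and with $8\dot J$ equal to the jump of $\dot Y$. It solves the linearized equation in the interior, varies $q$ conformally, and satisfies \eqref{AxisBC}. It also has
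\[
 \dot\rho=c\rho,\qquad \dot X/X=2c+O(e^{-s}),\qquad \dot\omega=O(e^{-3s}),
\]
and its $\dot\omega$ is constant on $s=0$.

For $h_2=h_1-k$ we therefore have $\dot\rho=0$ and $\dot X/X=O(e^{-\delta s})$. We can normalize $\dot Y$ to vanish on both halves of the axis. The linearized formula for $\pa_\theta Y$ gives
\[
 |\pa_\theta\dot Y|\le Ce^{(2-\delta)s}\sin^3\theta,\qquad s\ge0 .
\]
Integrating from the nearer half of the axis gives $\dot Y/X=O(e^{-\delta s})$.

\subsection*{Vanishing of the remainder}
The functions $(\rho,z)$ are isothermal coordinates for $q$. Regard them as cylindrical coordinates on Euclidean $\R^3$. Then (R2) says that $(X,Y)$ is a harmonic map from the complement of the axis to the hyperbolic plane. Since $h_2$ changes neither $\rho$ nor the conformal class of $q$, the pair $(\dot X,\dot Y)$ is a Jacobi field along this map. The target has negative curvature, so its squared length
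\[
 (\dot X^2+\dot Y^2)/X^2
\]
is subharmonic. This function is bounded and tends to zero at infinity. A line in $\R^3$ is removable for bounded subharmonic functions, so the maximum principle gives $\dot X=\dot Y=0$. Then $d\dot\omega=0$, and $\dot\omega=0$ by decay.

Write $\dot q=2vq$. By (R3), the trace-free part of the symmetric product of $dv$ and $d\rho$ vanishes. Since $d\rho\neq0$ in the interior, $v$ is constant. By \eqref{AxisBC} it is zero. Thus $h_2=0$, that is,
\[
 h=\Lie_Zg+k .
\]

It follows that $k$ satisfies \eqref{HorizonBC}, which for a variation of the Kerr parameters says $\dot\Omega=\dot\kappa=0$. Now $\Omega/\kappa=a/\sigma$, and $\kappa$ is positive and homogeneous of degree $-1$ in $(\sigma,a)$. Hence $\dot\sigma=\dot a=0$, so that $k=0$ and $c=0$.

We conclude that $h=2\delta^*Z^\flat$ with $Z^\flat=O(R^{1-\delta})$. Since $B_gh=0$, we have $PZ^\flat=0$. By Lemma \ref{OneForms}, $Z^\flat$ is a multiple of $dz$, and so $h$ is a multiple of $o$. This proves Proposition \ref{Models}(1). \qed

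\end{document}
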